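# BIC is strongly consistent for the number of states of a hidden Markov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bayesian information criterion (BIC) is a strongly consistent estimator of the number of states of a hidden Markov model (HMM), with no prior bound on that number. The result holds for every stationary ergodic HMM with finite-alphabet, Poisson or Gaussian emissions. We also prove that the log-likelihood ratio of an overfitted HMM is almost surely $O(\log\log n)$. Consequently, penalties of order $\log\log n$ suffice for consistency.

## 1. Results

Let the emission family $\mathcal F$, of dimension $\nu$, be one of the following:

- all laws on an alphabet of $m\ge2$ letters ($\nu=m-1$);
- Poisson laws with any mean $\lambda\ge0$ ($\nu=1$);
- Gaussian laws with any mean and known variance $\sigma_-^2>0$ ($\nu=1$);
- Gaussian laws with any mean and any variance at least $\sigma_-^2$ ($\nu=2$).

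In the last case the variance floor is needed to keep the likelihood bounded.

A $k$-state HMM has parameter $\theta=(Q,f_1,\dots,f_k)\in\Theta_k$, where $Q$ is any stochastic matrix and $f_i\in\mathcal F$. Put $\dim(k)=k(k-1)+k\nu$. Let $\hat p_k(y_1^n)$ be the supremum of the likelihood over $\Theta_k$ and over initial laws.

The observations $(Y_t)$ form a stationary ergodic HMM with emissions in $\mathcal F$, law $\mathbb P_0$ and densities $p_0$. The *order* $k_0$ is the least number of states of a stationary representation. Fix such a representation $\theta_0$. Its chain is irreducible, since an ergodic law is generated by a single closed class. We do not assume positivity, aperiodicity or identifiability.

**Theorem 1.** There are positive constants $C_k$, depending only on $k$ and $\mathcal F$, such that almost surely, for all large $n$,
$$\log\hat p_k(Y_1^n)-\log p_0(Y_1^n)\le C_k\log\log n\qquad\text{for all }k\ge1 .$$

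**Theorem 2.** Let $\hat k_n$ maximize $\log\hat p_k(Y_1^n)-\mathrm{pen}(n,k)$. Then $\hat k_n=k_0$ eventually almost surely in each of the following cases.

**(a)** The penalty is the BIC penalty $\frac12\dim(k)\log n$, and $k$ ranges over all positive integers.

**(b)** The penalty is $(k+C_1+\dots+C_k)\log\log n$, and $k$ ranges over all positive integers.

**(c)** The range is $k\le K$ for a fixed $K\ge k_0$, the penalty is $o(n)$, and $[\mathrm{pen}(n,k+1)-\mathrm{pen}(n,k)]/\log\log n\to\infty$.

We do not optimize the constants $C_k$, but the rate $\log\log n$ cannot be improved in general. Indeed, let the $Y_t$ be fair signs. The two-state model contains all binary Markov chains, so a Taylor expansion gives
$$\log\hat p_2-\log\hat p_1\ge\frac1{2n}\Big(\sum_{t<n}Y_tY_{t+1}\Big)^2-O(1)\quad\text{a.s.}$$
By the classical law of the iterated logarithm, penalties of size $o(\log\log n)$ are not strongly consistent.

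### Previous work

Building on [Fi, Ki, LN], Gassiat and Boucheron [GB] proved strong consistency for finite alphabets without a bound on the order. Their penalty is a cumulative sum of BIC-type penalties, of order $k^3\log n$. Chambaz, Garivier and Gassiat [CGG] obtained analogous results for Poisson and Gaussian emissions. These methods bound the log-likelihood ratio by $O(\log n)$, with a constant too large for BIC.

Csiszár and Shields [CS] proved consistency of BIC for the order of an observed Markov chain. The $\log\log n$ rate is known for Markov chains [Fi, vH] and for i.i.d. location mixtures [GvH]. For HMMs, Gassiat and van Handel [GvH] record that "consistency of BIC (even with a prior bound on the order) remains unknown"; see also [GR].

The obstacle is that an overfitted model contains chains that mix arbitrarily slowly. These make the likelihood ratio diverge [GK]. Later work on BIC [YBS], likelihood ratio tests [KS] and marginal likelihoods [CFK] imposes uniform mixing on the candidate models or on the support of the prior. Theorems 1 and 2 concern the unrestricted likelihood.

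### Method

We start from the key idea of Cerqueira, Gallo, Leonardi and Vera [CGLV] for block models, which has its roots in [KT, Fi, LN, GB]. On a set of good samples, one bounds the maximum likelihood by a multiple of a mixture likelihood, and then changes measure.

With a universal prior, that multiple is a power of $n$. In our argument the mixture appears only in the proof, so the prior may depend on $\mathbb P_0$. We construct one for which the multiple is a power of $\log n$.

To do so, we show that the log-likelihood is nearly a piecewise polynomial in $\theta$, with polylogarithmic degree and number of pieces. The likelihood is a product of matrices whose approximate rank falls from $k$ to $1$ as the product gets longer. We induct on this rank, so there are at most $k$ steps however slowly the chain mixes.

The alternation of approximation and subdivision is inspired by Yomdin [Yo]. Section 5 is in the spirit of the Blackwell–Cohn–Sonin decomposition of nonhomogeneous chains [So]. Section 6 uses skeleton approximation [GTZ].

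## 2. Discretization

Let $N$ be a large power of $2$ and put $L=\lceil\log^3N\rceil$. We treat all $n\in(N/2,N]$ together.

We use the Krichevsky–Trofimov inequality ([KT]; see the appendix of [CGLV]). Let $2\le k\le n$. Any i.i.d. probability of a sequence of at most $n$ symbols from $\{1,\dots,k\}$ exceeds its Dirichlet$(\frac12,\dots,\frac12)$ mixture probability by a factor of at most
$$\frac{\Gamma(\frac12)\Gamma(n+\frac k2)}{\Gamma(\frac k2)\Gamma(n+\frac12)}\le\Big(1+\frac{2n}k\Big)^{\frac{k-1}2}e^{k/2}\le\Big(\frac{23n}k\Big)^{\frac{k-1}2}.\tag{1}$$
The first estimate uses $(\log\Gamma)'(x)\le\log x$ and Stirling's lower bound.

**Lemma 3.** There are a set $\mathcal Y_N$ of observation values, a set $\mathcal F_N\subset\mathcal F$ of size at most $N^{C_0}$ with $C_0=C_0(\mathcal F)$, and a measurable rounding map $f\mapsto\bar f\in\mathcal F_N$, such that:

1. $\mathbb P_0(Y_1\notin\mathcal Y_N)=O(N^{-2})$.
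2. On $\mathcal Y_N$, we have $f\le e^{1/N}\bar f$ and $|\log\bar f|\le L/2$.
3. $\mathcal F_N$ has coordinates in $[-L,L]^{2\nu}$ in which $\log f(y)$ is affine, with slopes at most $L$ in absolute value, for each $y\in\mathcal Y_N$.
4. There is a prior $\omega_N$ on $\mathcal F$ such that, for every $f\in\mathcal F$ and every sequence of at most $N$ points of $\mathcal Y_N$,
$$\prod_tf(y_t)\le LN^{\nu/2}\int\prod_tg(y_t)\,\omega_N(dg).$$

*Proof.* For a finite alphabet, take $\mathcal Y_N$ to be the alphabet and $\bar f\propto\lfloor N^2f\rfloor+1$. The coordinates are the numbers $\log\bar f(y)$, and item 4 follows from (1).

For Poisson laws, take $\mathcal Y_N=\{0,\dots,\lfloor\log N\rfloor\}$. Cap $\lambda$ at $\log N$, which can only increase $f$ on $\mathcal Y_N$. Then round $\lambda$ up to a positive multiple of $N^{-2}$. The coordinates are $(\lambda,\log\lambda)$.

For Gaussian laws, take $\mathcal Y_N=[-\log N,\log N]$. Project the mean $\mu$ onto $\mathcal Y_N$ and cap $\sigma$ at $2\log N$. Both operations can only increase $f$ on $\mathcal Y_N$. Then round to a grid of mesh $N^{-2}$. The coordinates are the coefficients of the quadratic polynomial $\log f$ that vary with $f$.

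For item 4 in the last two cases, let $\omega_N$ be uniform on a grid of mesh $N^{-1/2}$ in $\sqrt\lambda$, $\mu$ or $(\mu,\sigma)$. The grid covers the same ranges, includes the value $\sigma_-$, and has $O(N^{\nu/2}\log^2N)$ points. Rounding the maximum likelihood estimate $\hat f$ up to a grid point $g$ costs at most $N\,\mathrm{KL}(\hat f\|g)=O(1)$ in log-likelihood. ∎

For $k\le\log N$, round the rows of $Q$ as in the finite-alphabet case. This gives a rounding $\theta\mapsto\bar\theta$ onto a set $S_k\subset\Theta_k$ of size $e^{O(L)}$.

A *word* is a string of at most $N$ points of $\mathcal Y_N$. For a word $u=y_1\cdots y_n$, put
$$A_y(\theta)(i,j)=f_i(y)Q(i,j),\qquad A_u=A_{y_1}\cdots A_{y_n},\qquad p_\theta(u)=k^{-1}\mathbf 1^\top A_u(\theta)\mathbf 1 .$$
Thus $p_\theta$ is the likelihood with uniform initial law, and
$$\hat p_k\le k\sup_\theta p_\theta,\qquad p_\theta(u)\le e^2p_{\bar\theta}(u).\tag{2}$$

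For $\theta\in S_k$, the entries of $A_y(\theta)$ lie in $[e^{-L},e^L]$. Changing the first and last index of a product shows that
$$\text{any two entries of }A_u(\theta)\text{ are within a factor }e^{4L}.\tag{3}$$
Consequently,
$$|\log p_\theta(uv)-\log p_\theta(u)-\log p_\theta(v)|\le4L.\tag{4}$$

## 3. Tame families

In Sections 3–6 we fix integers $d$ and $r_0$. **Implied constants depend only on $d$, $r_0$, $\mathcal F$ and the constants in the hypotheses.** In particular, they do not otherwise depend on $k\le\log N$. We assume that $N$ exceeds a threshold depending on these data, and a second threshold depending only on $\mathbb P_0$ and $\mathcal F$.

A quantity is *negligible* if it is at most $e^{-L^2/C}$ with $C=O(1)$.

Let $S\subset\mathbb R^d$ be finite. A family $\mathcal G$ of real functions on $S$ is **tame** if $S$ has a partition into $L^{O(1)}$ cells with the following property. On each cell, every $g\in\mathcal G$ equals a polynomial of degree $L^{O(1)}$ up to a negligible error.

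The family may be infinite, but the partition and the bounds are common to all its members. To prove tameness, we may first restrict to one cell of any partition of size $L^{O(1)}$.

**Lemma 4.** Let $\mathcal G$ be tame, and let $\epsilon,\rho\ge L^{-O(1)}$.

**(a)** Signed sums of $e^{O(L)}$ members of $\mathcal G$, plus arbitrary constants, form a tame family.

**(b)** Suppose $|g|\le L^{O(1)}$ for all $g\in\mathcal G$. Then $S$ has a partition into $L^{O(1)}$ cells, on each of which every $g\in\mathcal G$ oscillates by at most $\epsilon$.

**(c)** Let $\Phi$ be holomorphic with $|\Phi|\le2$ on a polydisc $\{\|z\|_\infty<\rho\}$ of any finite dimension. Let $z(\theta)$ have coordinates in $\mathcal G$, with $\|z(\theta)\|_\infty\le\rho/4$ on $S$. Then all the functions $\operatorname{Re}\Phi(z(\theta))$ of this form constitute a tame family.

*Proof.* Part (a) holds because addition does not increase degrees.

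(b) On a given cell, let $V$ be the space of restrictions of polynomials of degree at most $\Delta=L^{O(1)}$. Then $\dim V\le(\Delta+1)^d$. Choose $\dim V$ points $\theta_i$ of the cell that maximize the absolute value of the interpolation determinant. By Cramer's rule, the associated Lagrange polynomials satisfy $|\ell_i|\le1$ on the cell. Moreover, $v=\sum_iv(\theta_i)\ell_i$ for every $v\in V$.

Partition the cell according to the integers $\lfloor\ell_i/\eta\rfloor$. On each part, every $g$ oscillates by at most $L^{O(1)}\eta$ plus a negligible error. So a suitable $\eta=L^{-O(1)}$ gives oscillation at most $\epsilon$.

Each part is determined by the signs of $s=O(\dim V/\eta)$ polynomials $\ell_i-j\eta$. By Warren's theorem [Wa, PR], $s$ polynomials of degree at most $\Delta$ in $d$ variables have $O((s\Delta)^d)$ sign patterns in $\{-,0,+\}^s$. This is $L^{O(1)}$.

(c) Replace the coordinates of $z$ by their polynomial approximations. By Schwarz's lemma, this changes $\Phi$ negligibly. By Cauchy's estimate on complex lines, the homogeneous part of $\Phi$ of degree $j$ is at most $2^{1-j}$ in modulus on $\{\|z\|_\infty\le\rho/2\}$. Truncate the expansion at degree $L^2$. ∎

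## 4. The mixture comparison

### Contraction coefficients

For a $k\times k$ matrix $P$, let
$$|P|_r=\max_I\sum_J|\det P[I,J]|,$$
where $I,J$ range over $r$-element sets of states. Put $|P|_r=0$ for $r>k$. By Cauchy–Binet, $|\cdot|_r$ is submultiplicative. If $P$ is stochastic, bounding determinants by permanents gives
$$\sum_J|\det P[I,J]|\le\Pr(\text{independent draws from the rows in }I\text{ are distinct}).\tag{5}$$

For a positive matrix $A$ and a positive vector $w$, define the stochastic matrix $A^w=\operatorname{diag}(Aw)^{-1}A\operatorname{diag}(w)$, and put
$$\kappa_r(A)=\sup_{w>0}|A^w|_r\in[0,1].$$
This is a higher-order version of Birkhoff's contraction coefficient. Since $(AB)^w=A^{Bw}B^w$, we have $\kappa_r(AB)\le\kappa_r(A)\kappa_r(B)$. Also $\kappa_1=1$.

### Typical sequences

Let $\mathcal B$ be a measurable set of words. An *occurrence* of $\mathcal B$ is an interval $I$ with $Y_I\in\mathcal B$.

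**Lemma 5.** For every $\mathcal B$ there is a deterministic scale $\tau\in\{L^32^j:0\le j\le\log_2N\}$ such that, with probability at least $1-e^{-L^2}$:

**(a)** every subinterval of $[1,N]$ of length $\tau$ contains an occurrence;

**(b)** every subinterval of length at most $\tau$ contains at most $L^7$ disjoint occurrences.

*Proof.* Let $\chi_i(t)$ be the probability that $[1,t]$ contains an occurrence when the true hidden chain starts at $i$. Let $t\le N$ be the least power of $2$ with $\max_i\chi_i(t)\ge\frac12$, or $t=N$ if there is none. Put $\tau=L^3t$.

Part (a) is vacuous if $t=N$. Otherwise, from any state the chain reaches a maximizing state $i$ within $k_0$ steps with probability at least $\alpha_0=\alpha_0(\theta_0)>0$. So each window of length $(k_0+1)t$ contains an occurrence with conditional probability at least $\alpha_0/2$, given the past. Thus (a) fails with probability at most $N(1-\alpha_0/2)^{\lfloor L^3/(k_0+1)\rfloor}$.

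Part (b) is trivial if $t=1$. Otherwise $\chi_i(t/2)<\frac12$ for all $i$. Apply the strong Markov property at the successive earliest ends of disjoint occurrences. A window of length $t/2$ then contains $L^3$ disjoint occurrences with probability at most $2^{-L^3}$. If none of the at most $N$ windows does, an interval of length at most $\tau$ contains at most $2L^6+2L^3\le L^7$ disjoint occurrences. ∎

Let $p_*=p_{\bar\theta_0}$ and $D_\theta(u)=\log p_\theta(u)-\log p_*(u)$. For each $k\le\log N$ and $\theta\in S_k$, apply Lemma 5 to the following sets of words:

- $\{u:D_\theta(u)\le-L^3\}$, with scale $\tau_0(\theta)$;
- $\{u:\kappa_r(A_u(\theta))\le\frac12\}$ for $1\le r\le k$, with scale $\tau_r(\theta)$.

For $r=1$ the set is empty, so $\tau_1(\theta)>N$.

Call $y\in\mathcal Y_N^N$ **typical** if it satisfies the conclusions of Lemma 5 for all these sets, and if $D_\theta(u)\le2L^2$ for all these $\theta$ and all subwords $u$ of $y$. Subwords are always contiguous. A *typical word* is a subword of a typical sequence.

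Markov's inequality gives $\mathbb P_0(p_\theta(Y_I)>e^{L^2}p_0(Y_I))\le e^{-L^2}$, and $p_0\le k_0e^2p_*$ on words. A union bound shows that $Y_1^N$ is atypical with probability $O(1/N)+e^{O(L)-L^2}$. Hence
$$\text{almost surely, }Y_1^N\text{ is typical for all large dyadic }N.\tag{6}$$

### The comparison

Let $r_0\le k\le\log N$, and let $S\subset S_k$ be identified with a subset of $\mathbb R^d$. We say that $\mathrm{Tame}(T)$ holds if the functions
$$\theta\mapsto\log A_u(\theta)(i,j),\qquad u\text{ typical},\quad|u|\le T,\quad i,j\le k,$$
form a tame family on $S$.

The next lemma is the main step. It is proved in Section 6. Its constants do not depend on $T'/T$.

**Lemma 6.** Let $1\le r\le r_0$ and assume $\mathrm{Tame}(T)$. Suppose that for every $\theta\in S$:

**(i)** $\kappa_{r+1}(A_u(\theta))\le2^{-L^2}$ for every typical word $u$ of length $T$;

**(ii)** every typical word of length at most $T'$ has at most $L^{10}$ disjoint subwords $v$ with $\kappa_r(A_v(\theta))\le\frac12$.

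Then $\mathrm{Tame}(T')$ holds.

**Proposition 7.** Suppose that, for some $T$, $\mathrm{Tame}(T)$ holds and (i) holds with $r=r_0$. Then there is a set $S^*\subset S$ of size $L^{O(1)}$ such that, for all typical $y$ and all $N/2<n\le N$,
$$\max_{\theta\in S}p_\theta(y_1^n)\le p_*(y_1^n)+e\sum_{\theta\in S^*}p_\theta(y_1^n).$$

*Proof.* Partition $S$ into at most $L^{r_0}$ cells on which $\tau_1,\dots,\tau_{r_0}$ are constant. On a cell, put $T_{r_0+1}=T$ and $T_r=L^2\tau_r$ for $r\le r_0$.

By Lemma 5(a) and submultiplicativity, typical words of length $T_r$ have $\kappa_r\le2^{-L^2}$. By Lemma 5(b), condition (ii) holds with $T'=T_r$. So Lemma 6 gives $\mathrm{Tame}(T_{r+1})\Rightarrow\mathrm{Tame}(T_r)$ for $r=r_0,\dots,1$; the implication is trivial if $T_r\le T_{r+1}$. Since $T_1>N$, we obtain $\mathrm{Tame}(N)$.

If $\tau_0(\theta)\le N/2$, then $y_1^n$ has a subword with $D_\theta\le-L^3$. By (4),
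$$D_\theta(y_1^n)\le-L^3+4L^2+16L<0,$$
so $p_\theta(y_1^n)\le p_*(y_1^n)$.

If $\tau_0(\theta)>N/2$, there are at most $2L^7+1$ disjoint such subwords. Cutting greedily, we split $y_1^n$ into $O(L^7)$ single letters and words with $D_\theta>-L^3$. By (4) and typicality, $|D_\theta(y_1^n)|=O(L^{10})$.

Hence, by (3), the tame family
$$\theta\mapsto\log A_{y_1^n}(\theta)(i,j)-\log p_*(y_1^n)$$
is bounded by $L^{O(1)}$ on $\{\theta\in S:\tau_0(\theta)>N/2\}$. Apply Lemma 4(b) on this set with $\epsilon=1$, and let $S^*$ contain one point from each cell. ∎

## 5. Separated Markov chains

Fix $r\le r_0$. We write $\tilde O(x)$ for a number, or a matrix with entries, bounded in modulus by $(2k)^{O(1)}x$. Put
$$\beta=\frac{(16k)^{-2r}}{2\,r!},\qquad c=(2k)^{-C}.$$
The constants in $\tilde O$ will not depend on $C$. We choose $C=C(r)$ so large that every term $\tilde O(c)$ below is at most $(\beta/100)^{r+3}$. Note that $c\ge L^{-O(1)}$.

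Let $P_1,\dots,P_R$ be stochastic $k\times k$ matrices, and write $P_{b,b'}=P_{b+1}\cdots P_{b'}$.

An interval $[s,t]\subset\{0,\dots,R\}$ is **$c$-separated** if there are stochastic matrices $M_s$ of size $r\times k$ and $H_t$ of size $k\times r$ such that all diagonal entries of $\Lambda=M_sP_{s,t}H_t$ are at least $1-c$. Informally, the chain carries $r$ labels across the interval almost without error.

For $b\in[s,t]$, put $M_b=M_sP_{s,b}$ and $H_b=P_{b,t}H_t$, so that $M_bH_b=\Lambda$. Subintervals of separated intervals are separated, and so are singletons.

A state $j$ is an **$a$-core** at time $b$ if $M_b(a,j)\ge\beta$. In that case $M_bH_b=\Lambda$ gives
$$H_b(j,a)\ge1-c/\beta,\qquad M_b(a',j)\le2c\quad(a'\ne a).\tag{7}$$

**Lemma 8.** Let $[s,t]$ be $c$-separated.

**(a)** For $s\le b<b'\le t$,
$$P_{b,b'}=H_b\Lambda^{-1}M_{b'}+\tilde O(|P_{b,b'}|_{r+1}).$$
In particular, if $|P_{b,b'}|_{r+1}\le c$ and $j$ is an $a$-core at time $b$, then $P_{b,b'}(j,\cdot)=M_{b'}(a,\cdot)+\tilde O(c)$.

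**(b)** For each $b\in[s,t]$ let $J_b=(j_b^1,\dots,j_b^r)$, where $j_b^a$ is an $a$-core at time $b$. Then the off-diagonal entries of all the matrices
$$P_b[J_{b-1},J_b]\quad(s<b\le t),\qquad P_{b-1,b+1}[J_{b-1},J_{b+1}]\quad(s<b<t)$$
have total sum $\tilde O(c)$.

*Proof.* (a) By the Schur complement formula, the $(i,j)$ entry of the difference is
$$\frac1{\det\Lambda}\det\left[\begin{pmatrix}M_b\\e_i^\top\end{pmatrix}P_{b,b'}\begin{pmatrix}H_{b'}&e_j\end{pmatrix}\right].$$
Apply Cauchy–Binet and $\det\Lambda\ge\frac12$. The second assertion follows from (7).

(b) Run the chain $(Z_b)$ from the law $M_s(a,\cdot)$. Then $\xi_b=H_b(Z_b,a)$ is a martingale in $[0,1]$ with mean at least $1-c$. Therefore
$$\sum_b\mathbb E(\xi_b-\xi_{b-1})^2\le c,\qquad\sum_b\mathbb E(\xi_{b+1}-\xi_{b-1})^2\le2c.$$
The chain is at $j_{b-1}^a$ with probability at least $\beta$. By (7), moving from there to an $a'$-core with $a'\neq a$ changes $\xi$ by at least $\frac12$. So the entries in row $a$ contribute at most $12c/\beta$ in total. ∎

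**Lemma 9.** Let $B_1,\dots,B_R$ be positive matrices and $w_R$ a positive vector. Put $w_{b-1}=B_bw_b$ and $P_b=B_b^{w_b}$. Assume:

- the entries of each $w_b$, and of each product of consecutive $B_b$, are within a factor $e^{4L}$ of each other;
- at most $L^{10}$ disjoint products of consecutive $B_b$ have $\kappa_r\le\frac12$.

Then $\{0,\dots,R\}$ is a disjoint union of $L^{O(1)}$ intervals that are $(c/2)$-separated.

*Proof.* Cut greedily into at most $L^{10}+1$ intervals $[s,t]$ such that either $s=t$ or $A=B_{s+1}\cdots B_t$ has $\kappa_r(A)>\frac12$. Consider the second case.

Some $A^w$ has an $r\times r$ minor of modulus at least $1/(2k^r)$. Since $(Aw)_i\ge(\min A)(\max w)$, the same minor of $A$ has modulus at least $(\min A)^r/(2k^r)$. By the first assumption, the same minor of $P_{s,t}=A^{w_t}$ has modulus at least $e^{-O(L)}$.

Let $J$ be its column set, and put $v_b=\max_I|\det P_{b,t}[I,J]|$. Cauchy–Binet gives
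$$v_b\le|P_{b,b'}|_r\,v_{b'}\qquad(b<b').$$
So $v_b$ is nondecreasing, from $v_s\ge e^{-O(L)}$ to $v_t=1$.

Let $c'=(c/2k)^2$. Split $[s,t]$ into $O(L/c')$ intervals $[b,b']$ with $v_b\ge(1-c')v_{b'}$. For each of them, $P=P_{b,b'}$ satisfies $|P|_r\ge1-c'$. By (5), there are rows $i_1,\dots,i_r$ with
$$P(i_a,j)P(i_{a'},j)\le c'\qquad\text{for all }j\text{ and }a\ne a'.$$
Let $M_b$ select these rows, and let $H_{b'}$ send each $j$ to a label $a$ maximizing $P(i_a,j)$. If $j$ is not sent to $a$, then $P(i_a,j)\le\sqrt{c'}$. Hence $\Lambda(a,a)\ge1-k\sqrt{c'}=1-c/2$. ∎

## 6. Proof of Lemma 6

Consider a typical word $u$ with $T<|u|\le T'$, and a column index $j_*$. Every refinement of the partition below is made for all pairs $(u,j_*)$ at once.

Cut $u$ into $R$ blocks of length $T$ and a last block of length between $1$ and $T$. Let $B_b(\theta)$ be the matrix of block $b$, divided by its $(1,1)$ entry. Put
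$$w_R=B_{R+1}e_{j_*},\qquad w_{b-1}=B_bw_b,\qquad P_b=B_b^{w_b}.$$
By Lemma 4(a), it suffices to show that the functions $\log w_0(\theta)(i)$ form a tame family.

The functions $\log B_b(\theta)(i,j)$ are tame and bounded by $4L$. By Lemma 4(b), we may assume that they oscillate by at most $1/100$ on $S$.

By (3), (ii) and Lemma 9, each $\theta$ has a partition of $\{0,\dots,R\}$ into $L^{O(1)}$ intervals that are $(c/2)$-separated for $(P_b(\theta))$. We call these the *$\theta$-intervals*.

Given $\vartheta\in S$, working *in the gauge of $\vartheta$* means replacing $B_b(\theta)$ by
$$\hat B_b=\operatorname{diag}(w_{b-1}(\vartheta))^{-1}B_b(\theta)\operatorname{diag}(w_b(\vartheta)).$$
Then
$$\hat B_b(i,j)=P_b(\vartheta)(i,j)\,e^{z_b(i,j)},\qquad z_b(i,j)=\log\frac{B_b(\theta)(i,j)}{B_b(\vartheta)(i,j)}.\tag{8}$$
A hat on any other matrix means that it is built from the $\hat B_b$.

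### Step 1: reduction to rank $r$

Fix $\theta_1\in S$. Using the matrices $M_b$ of the $\theta_1$-intervals, choose states $j_b^a$ with $M_b(a,j_b^a)\ge1/k$. Put $J_b=(j_b^1,\dots,j_b^r)$. These tuples stay fixed for the rest of the proof.

Call block $b$ *internal* if $b-1$ and $b$ lie in the same $\theta_1$-interval. Whenever the blocks involved are internal, define, for every $\theta\in S$,
$$U_b=B_b[J_{b-1},J_b],\qquad V_b=(B_bB_{b+1})[J_{b-1},J_{b+1}],\qquad F_b=U_b^{-1}V_b.$$

Work in the gauge of $\theta_1$. By (i), Lemma 8(a), (7) and (8), the matrices $\hat U_b$ and $\hat V_b$ have diagonal entries in $[1/(4k),2]$ and off-diagonal entries $\tilde O(c)$. So they are invertible, and
$$\frac{\det U_b\,\det U_{b+1}}{\det V_b}\ge(16k)^{-2r},\tag{9}$$
$$\text{the identity is the only permutation }\sigma\text{ maximizing }\prod_aU_b(a,\sigma(a)).\tag{10}$$
Statements (9) and (10) do not depend on the gauge.

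Now replace each internal $B_b(\theta)$ by the rank-$r$ matrix
$$B_b[\cdot,J_b]\,U_b^{-1}\,B_b[J_{b-1},\cdot].\tag{11}$$
This preserves the rows $J_{b-1}$ and the columns $J_b$, and hence $U_b$, $V_b$ and $F_b$.

In the gauge of $\theta_1$, each entry changes by an $(r+1)$-minor of $\hat B_b$ divided by $\det\hat U_b$. The matrix $\hat B_b$ has the form $B_b(\theta)^w$ with rows scaled by factors at most $2$. So by (i) the change is $\tilde O(2^{-L^2})$, while the entries themselves are at least $e^{-O(L)}$.

Thus the new matrices are positive. Since $R\le N$, every entry of every product changes by a negligible relative amount. From now on we use the new matrices, and recompute $w_b$ and $P_b$ from them. Tameness is unaffected, the oscillations are at most $1/50$, and all $\theta$-intervals remain $c$-separated.

### Step 2: the same states are cores for every parameter

Fix $\theta\in S$ and work in its own gauge. Let $[s,t]$ be the intersection of a $\theta$-interval with a $\theta_1$-interval. Let $M_b,H_b,\Lambda$ now refer to the chain of $\theta$, and put $X_b=M_b[\cdot,J_b]$.

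The blocks of $[s,t]$ have rank $r$, so Lemma 8(a) gives exactly
$$\hat U_b=H_{b-1}[J_{b-1},\cdot]\Lambda^{-1}X_b,\qquad\hat V_b=H_{b-1}[J_{b-1},\cdot]\Lambda^{-1}X_{b+1}.\tag{12}$$
For $s<b<t$, the left side of (9) therefore equals $\det H_b[J_b,\cdot]\det X_b/\det\Lambda$. A stochastic matrix has determinant of modulus at most $1$, so $|\det X_b|\ge r!\,\beta$. Hence there is a permutation $\sigma_b$ such that each $j_b^a$ is a $\sigma_b(a)$-core.

Let $s+1<b<t$. By Lemma 8(a) and (7), the entry $\hat U_b(a,a')$ is at least $\beta/2$ if $\sigma_{b-1}(a)=\sigma_b(a')$, and is $\tilde O(c)$ otherwise. So (10) forces $\sigma_{b-1}=\sigma_b$. After relabelling the rows of $M$ and the columns of $H$, each $j_b^a$ is an $a$-core throughout $[s+1,t-1]$.

Call such a shortened interval *good for $\theta$* if it has at least three points. There are $L^{O(1)}$ good intervals, and they cover all but $L^{O(1)}$ times.

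Now let $[s,t]$ denote a good interval. On it, $\hat U_b$ and $\hat V_b$ have diagonal entries in $[\beta/2,1]$ and off-diagonal entries $\tilde O(c)$. For $s<b<t$, let $\delta_b$ be the sum of their off-diagonal entries. Lemma 8(b) gives
$$\sum_b\delta_b=\tilde O(c).\tag{13}$$

The off-diagonal entries of $\hat F_b$ are $\tilde O(\delta_b)$. By (12), $X_b\hat F_b=X_{b+1}$. Since $X_b(a,a)\in[\beta,1]$, we get
$$\hat F_b(a,a)=\frac{X_{b+1}(a,a)}{X_b(a,a)}\big(1+\tilde O(\delta_b)\big).$$
Multiplying these identities and using (13),
$$\beta/2\le\prod_{b\le l<b'}\hat F_l(a,a)\le2/\beta\qquad(s<b\le b'\le t).\tag{14}$$

### Step 3: the relative weights of the labels

Let $g_b^a(\theta)=\log F_b(\theta)(a,a)$ where $F_b$ is defined, and $g_b^a=0$ elsewhere. We first check that these functions are well defined and tame.

Work in the gauge of $\theta_1$, and let $z$ in (8) be complex with $\|z\|_\infty<1/8$. Compared with its value at $z=0$, the ratio $\hat V_b(a,a)/\hat U_b(a,a)$ is multiplied by an average of numbers $e^\zeta$ with $|\zeta|<3/8$. The off-diagonal entries of $\hat U_b$ and $\hat V_b$ at most double in modulus. Since $e^{3/8}-1<0.46$, the matrix $\hat F_b(z)$ is holomorphic, with positive diagonal at real $z$, and
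$$\left|\frac{\hat F_b(z)(a,a)}{\hat F_b(0)(a,a)}-1\right|\le\frac12.\tag{15}$$
So the $g_b^a$ are tame by Lemma 4(c). By Lemma 4(a), so are the sums
$$G_b^a=\sum_{l<b}(g_l^a-g_l^1).$$

We claim that $|G_b^a|\le L^{O(1)}$. In the gauge of any $\vartheta$,
$$g_b^a=\log\hat F_b(a,a)+\log w_b(\vartheta)(j_b^a)-\log w_{b+1}(\vartheta)(j_{b+1}^a),$$
and the entries of each $w_b(\vartheta)$ are within a factor $e^{O(L)}$ of each other.

Taking $\vartheta=\theta_1$ shows that each single term $g_b^a-g_b^1$ is $O(L)$. Taking $\vartheta=\theta$, the $w$-terms telescope. By (14), any sum of consecutive terms in the interior of an interval that is good for $\theta$ is then $O(L)$ as well. The claim follows from Step 2.

### Step 4: a holomorphic formula for the whole product

By Lemma 4(b), restrict to a cell on which all the functions $\log B_b(i,j)$ and $G_b^a$ oscillate by at most $\epsilon=L^{-O(1)}$, to be chosen below. Pick $\theta_2$ in this cell, and use its gauge and its good intervals. With $z=z(\theta)$ as in (8), put
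$$x_b=\operatorname{diag}\big(G_b^a(\theta)-G_b^a(\theta_2)\big)_{a\le r},\qquad\lambda_b=g_b^1(\theta)-g_b^1(\theta_2).$$

On a good interval $[s,t]$, formula (11) gives
$$\hat B_{s+1}\cdots\hat B_t=\hat B_{s+1}[\cdot,J_{s+1}]\;\hat F_{s+1}\cdots\hat F_{t-1}\;\hat U_t^{-1}\hat B_t[J_{t-1},\cdot].$$
For $s<b<t$, set
$$E_b=e^{-\lambda_b}e^{x_b}\hat F_b(z)e^{-x_{b+1}}.\tag{16}$$
By the definition of $G$, the diagonal of $E_b$ is exactly that of $\hat F_b(0)$. The product above equals $e^{\lambda_{s+1}+\dots+\lambda_{t-1}}\Psi$, where
$$\Psi=\hat B_{s+1}[\cdot,J_{s+1}]\,e^{-x_{s+1}}E_{s+1}\cdots E_{t-1}\,e^{x_t}\,\hat U_t^{-1}\hat B_t[J_{t-1},\cdot].$$

We extend $\Psi$ to *independent* complex variables $(z,x)$ with $\|(z,x)\|_\infty<1/8$, as follows.

- The diagonal of $E_b$ is kept equal to that of $\hat F_b(0)$.
- The off-diagonal entries of $E_b$ are given by (16), with $e^{\lambda_b}=\hat F_b(z)(1,1)/\hat F_b(0)(1,1)$.

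At the points $(z(\theta),x(\theta))$, this agrees with the original $\Psi$.

By Step 2, the proof of (15) also applies in the gauge of $\theta_2$. So $E_b$ is holomorphic, with off-diagonal entries $\tilde O(\delta_b)$.

Let $\Pi_b$ be the product of the diagonal parts of $E_{s+1},\dots,E_b$, with $\Pi_s=I$. By (14), $\Pi_b^{\pm1}=\tilde O(1)$. Hence, by (13),
$$E_{s+1}\cdots E_{t-1}=\Big[\prod_b\Pi_{b-1}E_b\Pi_b^{-1}\Big]\Pi_{t-1}=\Big[\prod_b\big(I+\tilde O(\delta_b)\big)\Big]\Pi_{t-1}=\tilde O(1).$$
So $\Psi$ is holomorphic and $\tilde O(1)$, whatever the length of the interval. Its value at the origin is the stochastic matrix $P_{s,t}(\theta_2)$.

Only $L^{O(1)}$ blocks lie outside the good intervals. For each of them, $\hat B_b(z)$ is also holomorphic, bounded, and stochastic at the origin. Multiply all the factors in order, and apply the product to the vector $(e^{z_{R+1}(i,j_*)})_i$. This yields
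$$\frac{w_0(\theta)(i)}{w_0(\theta_2)(i)}=e^{\lambda(\theta)}\,\Phi_i(z(\theta),x(\theta)).$$
Here $\lambda$ is a sum of at most $N$ of the $\lambda_b$, and is therefore tame. The vector $\Phi$ is a product of $L^{O(1)}$ holomorphic factors.

By Schwarz's lemma, each factor is within $\tilde O(\rho)$ of its value at the origin when $\|(z,x)\|_\infty<\rho$. Those values are stochastic matrices and the vector $\mathbf 1$. So there is $\rho=L^{-O(1)}$ such that $|\Phi_i-1|\le\frac12$ on this polydisc, and $\rho$ can be chosen independently of $\epsilon$, $\theta_2$, $u$ and $j_*$.

Take $\epsilon=\rho/4$ and apply Lemma 4(c) to $\log\Phi_i$. The functions $\log w_0(\theta)(i)$ are tame. ∎

## 7. Proofs of the theorems

### Underestimation

The next lemma is standard in spirit. We include a proof because we assume no identifiability.

**Lemma 10.** Almost surely, $n^{-1}\log p_0(Y_1^n)$ converges to a finite constant $\eta$, and $\limsup n^{-1}\log\hat p_k(Y_1^n)<\eta$ for each $k<k_0$.

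*Proof.* The numbers $a_\ell=\mathbb E_0\log p_0(Y_1^\ell)$ are finite, superadditive and $O(\ell)$. Hence $a_\ell/\ell\to\eta:=\sup_\ell a_\ell/\ell$.

Let $p_\theta^+$ be the likelihood maximized over the initial state. It is submultiplicative, and $p_\theta^+\le kp_\theta$. Since $p_0$ is within a constant factor of $p_{\theta_0}^+$, Kingman's subadditive ergodic theorem gives the first assertion.

In the Poisson and Gaussian cases, compactify $\mathcal F$ by one point at infinity, viewed as a law that emits only an extra symbol. For each ordinary $y$, the map $f\mapsto f(y)$ is then continuous, and these maps are uniformly bounded.

Let $k<k_0$, and let $\theta$ lie in the compactified $\Theta_k$. We claim that $\mathbb E_0\log p_\theta^+(Y_1^\ell)<\ell\eta$ for some $\ell$.

Otherwise $\mathbb E_0\log(p_0/p_\theta)(Y_1^\ell)\le\log k$ for all $\ell$. Then $\mathbb P_0$ has finite relative entropy with respect to the law $\mathbb P_\theta$ on infinite sequences, so $\mathbb P_0\ll\mathbb P_\theta$. Under $\mathbb P_\theta$, empirical frequencies of cylinder sets converge to the stationary law of a closed class of $\theta$. Under $\mathbb P_0$, they converge to $\mathbb P_0$. So $\mathbb P_0$ is generated by a class of at most $k$ states, none of which emits the extra symbol. This contradicts the definition of $k_0$.

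By monotone convergence, the claim persists with $p_\theta^+$ replaced by its supremum over a small neighbourhood of $\theta$. That supremum is still submultiplicative. Apply Kingman's theorem to each member of a finite subcover. ∎

The emission densities are uniformly bounded. So Lemma 10 gives a constant $C(\mathbb P_0)$ such that, eventually almost surely,
$$\log\hat p_k-\log p_0\le C(\mathbb P_0)\,n\qquad\text{for all }k.\tag{17}$$

### Change of measure

Let $q_{k,N}$ be any deterministic probability mixtures of HMM likelihoods. Then $q_{k,N}(Y_1^n)/p_0(Y_1^n)$ is a nonnegative supermartingale in $n$ with mean at most $1$. By Ville's maximal inequality, it ever exceeds $k^2L$ with probability at most $1/(k^2L)$. This is summable over $k$ and dyadic $N$. Hence, almost surely, for all large dyadic $N$,
$$q_{k,N}(Y_1^n)\le k^2L\,p_0(Y_1^n)\qquad\text{for all }k,n.\tag{18}$$

### Proof of Theorem 1

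Fix $k$. Give $S=S_k$ the coordinates $\log Q(i,j)$ together with those of Lemma 3, so that $d=k^2+2\nu k$. The functions $\log A_y(\theta)(i,j)$ are affine, so $\mathrm{Tame}(1)$ holds. Also $\kappa_{k+1}=0$. Thus Proposition 7 applies with $r_0=k$ and $T=1$.

Together with (2), it gives a mixture $q_{k,N}$ such that
$$\hat p_k(y_1^n)\le L^{C_k'}q_{k,N}(y_1^n)\qquad(y\text{ typical},\ N/2<n\le N).$$
This holds once $N\ge N_k$ and $N$ exceeds a threshold independent of $k$. The constants $C_k'$ and $N_k\ge e^k$ depend only on $k$ and $\mathcal F$.

Now (6) and (18) prove the required bound simultaneously for all $k$ with $N_k\le N$. For the remaining $k$, (17) eventually gives $\log\hat p_k-\log p_0\le n^2\le N_k^2$. Enlarging $C_k$ completes the proof. ∎

### Proof of Theorem 2

We have $\hat p_{k_0}\ge p_0$, and all the penalties are $o(n)$ for fixed $k$. So Lemma 10 excludes $k<k_0$. Parts (b) and (c) then follow from Theorem 1.

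For (a), choose integers $h$ and $r_0$ with
$$h\nu/4\ge\tfrac12\dim(k_0)+4,\qquad r_0\ge50C_0h.$$
Put $d=2\nu h$ and $K=\max(h,r_0,k_0,100)$.

Theorem 1 excludes $k_0<k\le K$. Since $\dim(k)\ge k^2$, (17) excludes $k>\sqrt n$. For $K<k\le\sqrt n$, we construct mixtures such that, on typical sequences,
$$\hat p_k\le k\Big(\frac{23n}k\Big)^{\frac{k(k-1)}2}(LN^{\nu/2})^k\,\gamma_k\,q_{k,N},\qquad
\gamma_k=\begin{cases}1,&k>\log N,\\ L^{O(1)}N^{-h\nu/4},&k\le\log N.\end{cases}\tag{19}$$
All constants here are uniform in $k$.

**The case $k>\log N$.** For each hidden path, the complete likelihood factors over the rows of $Q$ and the emission laws. Apply (1) to each row and item 4 of Lemma 3 to each emission law. Summing over paths gives (19).

**The case $k\le\log N$.** Write $\theta=(\phi,\psi)$ with $\phi=(f_1,\dots,f_h)$. Apply the preceding argument to $\psi$ only, and then round using (2). This gives
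$$\hat p_k\le e^2k\Big(\frac{23n}k\Big)^{\frac{k(k-1)}2}(LN^{\nu/2})^{k-h}\sum_\psi\varpi(\psi)\max_{\phi\in\mathcal F_N^h}p_{\phi,\psi},$$
where $\varpi$ is the image under rounding of the product of the Dirichlet priors and the priors $\omega_N$. It remains to bound the sum by $L^{O(1)}N^{h\nu/4}$ times a mixture.

Let $\alpha=N^{-1/20}$. Call $\psi$ *irregular* if at least $r_0$ rows of $Q$ have an entry below $\alpha$, and *regular* otherwise.

An entry below $\alpha$ was below $2\alpha$ before rounding, and a single Dirichlet coordinate has density at most $\sqrt{k/x}$ at $x$. The rows are independent, so
$$\varpi(\text{irregular})\le\big(2k^2\sqrt{2k\alpha}\big)^{r_0}\le N^{-r_0/50}\le|\mathcal F_N|^{-h}.$$
Bounding the maximum over $\phi$ by a sum, the irregular $\psi$ contribute a mixture of total mass at most $1$.

Now fix a regular $\psi$. Any $r_0+1$ rows of $Q$ include two whose entries are all at least $\alpha$. In $A_y^w=Q^w$, both rows give mass at least $\alpha$ to a state maximizing $w$. By (5), $\kappa_{r_0+1}(A_y)\le1-\alpha^2$. Therefore, for words of length $T=\lceil N^{1/8}\rceil$,
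$$\kappa_{r_0+1}(A_u)\le\exp(-N^{1/40})\le2^{-L^2}.$$

Cut $\mathcal F_N^h\subset[-L,L]^d$ into cubes of side $1/(16\nu TL)$. There are $L^{O(1)}N^{h\nu/4}$ cubes. Fix a nonempty one, with a reference parameter $\theta'$ having emission laws $f_i'$. For a word $u$ with $|u|\le T$, the functions
$$z_t(i)=T\log\frac{f_i(y_t)}{f_i'(y_t)}$$
are affine in the coordinates of $\phi$, and are bounded by $1/8$ on the cube.

The ratio $A_u(\theta)(i,j)/A_u(\theta')(i,j)$ is an average, over hidden paths $(i_t)$, of $\exp(T^{-1}\sum_tz_t(i_t))$. For complex $\|z\|_\infty<\frac12$, this average is within $e^{1/2}-1<0.65$ of $1$. Applying Lemma 4(c) to its logarithm gives $\mathrm{Tame}(T)$ on the cube.

So Proposition 7 applies to each cube, with $d$ and $r_0$ independent of $k$. Summing over cubes and averaging over $\psi$ proves (19).

**Conclusion.** Since $k>100$ and $N<2n$, (19) gives
$$\begin{aligned}\log\frac{\hat p_k}{q_{k,N}}&\le\tfrac12\dim(k)\log n-\tfrac12k(k-1)+O(k\log L)+\log\gamma_k\\&\le\tfrac12\dim(k)\log n-\tfrac14k^2+\log\gamma_k+O(\log^2L).\end{aligned}$$
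In both ranges of $k$, for large $n$,
$$-\tfrac14k^2+\log\gamma_k\le-\tfrac{h\nu}4\log n+O(\log L).$$
By (6), (18) and the choice of $h$, eventually almost surely,
$$\log\hat p_k-\log p_0\le\tfrac12\big(\dim(k)-\dim(k_0)\big)\log n-\log n$$
for all $K<k\le\sqrt n$. Each such $k$ therefore has a strictly smaller BIC score than $k_0$. ∎
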